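\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\RS}{\mathsf{RS}}
\newcommand{\FRI}{\textsf{FRI}}
\newcommand{\commit}{\textsf{COMMIT}}
\newcommand{\query}{\textsf{QUERY}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ev}{_{\mathrm{ev}}}
\newcommand{\od}{_{\mathrm{od}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sh}{share}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\poly}{poly}

\begin{document}
\title{FRI Is Sound up to Capacity in Every Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
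\maketitle

\begin{abstract}
The \FRI{} protocol tests proximity to a Reed--Solomon code of rate $\rho$, and its soundness governs the length of many succinct arguments. A cheating prover can always pass one query with probability $\rho$. [Ben-Sasson, Goldberg, Kopparty, Saraf, ITCS 2020] showed that a variant of \FRI{} nearly meets this limit if Reed--Solomon codes have polynomial list size up to capacity. At a fixed gap from capacity, that hypothesis has recently been proved in large characteristic and refuted for binary fields.

We prove that the original protocol nearly meets the limit whatever the list size. Let the code and the input word be defined over $\F_q$, and let the verifier draw its challenges from $\F_{q^e}$. For every $\eps>0$, except with probability $q^{\poly(1/\eps)-e}$, a word that is $\delta$-far from the code passes one query with probability at most $\max\{1-\delta,\rho+\eps\}$. This holds for every additive and every multiplicative \FRI{} domain.
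\begin{itemize}
\item Over binary fields, a constant extension degree gives soundness up to capacity. This includes codes for which mutual correlated agreement fails just beyond the Johnson radius.
\item Over prime fields of size $\poly(n)$, where $n$ is the blocklength, an extension degree polynomial in $1/\eps$ suffices. Earlier analyses for all domains need an exponential one.
\end{itemize}
The proof explains the prover's messages by rational functions with few poles. We show that folding cancels any given pole in only a small fraction of the Galois conjugates of the transcript, while a pole of the input would appear in all of them.
\end{abstract}

\section{Introduction}

Hash-based succinct arguments reduce the correctness of a computation to the claim that certain committed functions have low degree. The verifier is left with a Reed--Solomon (RS) proximity test. It has oracle access to $f:D\to\F_q$, where $D\subseteq\F_q$ has size $n$. With the help of an untrusted prover, it must distinguish members of
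\[
\RS[\F_q,D,\rho]=\{p|_D \mid p\in\F_q[X],\ \deg p<\rho n\}
\]
from words that are $\delta$-far from this code in relative Hamming distance.

The standard solution is the \FRI{} protocol of Ben-Sasson, Bentov, Horesh and Riabzev~\cite{BBHR18}. The prover repeatedly folds the word in half according to random challenges. The verifier then checks the folds along $\ell$ random paths, which we call queries. If a far word passes one query with probability $\alpha$, then $\lambda$ bits of security cost $\ell\approx\lambda/\log_2(1/\alpha)$ queries. A prover can always achieve $\alpha\ge\rho$ by interpolation. The question is whether it can do noticeably better.

\subsection{Soundness versus list size}

For very far words, and ignoring lower order terms, Ben-Sasson, Kopparty and Saraf proved $\alpha\le\rho^{1/4}$~\cite{BKS18}. Ben-Sasson, Goldberg, Kopparty and Saraf~\cite{BGKS20} improved this to $\rho^{1/3}$ and showed that this is tight when $D$ is the whole challenge field. They asked whether a larger field helps. They also introduced \textsf{DEEP-FRI}, which achieves the Johnson bound $\sqrt\rho$. It achieves $\rho$ under their Conjecture~2.3, that all RS codes have polynomial lists up to capacity. The proximity gaps theorem~\cite{BCIKS23} then gave $\sqrt\rho$ for \FRI{} itself over large fields.

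Current analyses treat one fold at a time. They rely on \emph{mutual correlated agreement}~\cite{ACFY25}: for most $z$, if $u^*+zu$ equals a codeword on a large set, then so do $u^*$ and $u$. Large lists yield counterexamples to this property~\cite{CS25,BCHKS25,GYXK26}, so this approach depends on list size. Here is what is now known.

In large characteristic, Brakensiek, Chen, Putterman, Zhang and Zheng~\cite{BCPZZ26} proved that lists are polynomial at agreement $\rho+\eps$ for every fixed $\eps$. Jeronimo~\cite{Jer26} obtained mutual correlated agreement in the same range; see also~\cite{HKS26}. The exponents of these polynomial bounds grow at least exponentially with $1/\eps$. The statements fail when $\eps=O(1/\log n)$~\cite{CS25,Kam26}. Better bounds are known for folded or random RS codes~\cite{GG25} and for specially chosen domains~\cite{YZ26}.

In characteristic two the conjecture is false. Alrabiah, Goyal and Guruswami~\cite{AGG26}, Zhu~\cite{Zhu26}, and Dao, Kominers, Thaler and Zheng (see~\cite{AGG26}) found lists of size $n^{\Omega(\log n)}$ just beyond the Johnson radius. For these codes, mutual correlated agreement fails there over every challenge field of polynomial size.

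\subsection{\FRI{} up to capacity}

We show that large lists do not limit the soundness of the proximity test. We leave the protocol unchanged and use the customary arrangement in which the challenges come from an extension of the field of the code.

\begin{theorem}[Main; see Theorem~\ref{thm:fri}]\label{thm:intro}
Let $D\subseteq\F_q$ be any additive or multiplicative \FRI{} domain, let $0<\eps<1-\rho$, and put $m=\lceil100/\eps\rceil$. Run \FRI{} on $f:D\to\F_q$ with challenges from $\F_{q^e}$. For every prover, the following holds except with probability $q^{2m^{23}-e}$ over the challenges. If the set $T\subseteq D$ of accepted queries has size at least $(\rho+\eps)n$, then $f$ equals a codeword of $\RS[\F_q,D,\rho]$ on all of $T$.
\end{theorem}

The soundness error for a $\delta$-far word is therefore at most
\begin{equation}\label{eq:main}
q^{\poly(1/\eps)-e}+\max\{1-\delta,\ \rho+\eps\}^{\ell}.
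\end{equation}
For the farthest words, this asymptotically halves the number of queries given by the Johnson bound. To our knowledge, no such bound was known for all binary domains, even with a challenge field of quasi-polynomial size. In large characteristic with $q=\poly(n)$, it lowers the extension degree from exponential to polynomial in $1/\eps$.

The result has three limitations. The exponent $23$ is not optimized, and we claim nothing for deployed parameters. If the input takes values in $\F_{q^e}$, we obtain a rational function with few poles in place of a codeword; Section~\ref{sec:tight} shows that this is unavoidable. Finally, we prove no bound on list size, so steps of a proof system that need one, such as \textsf{DEEP-ALI}~\cite{BGKS20}, are not improved.

\subsection{Trading lists for poles}

Apply an automorphism of $\F_{q^e}/\F_q$ to a transcript. The result is another transcript with the same input and the same accepted set. With respect to polynomial conditions of low degree, the conjugate challenges behave as if they were independent. One run of \FRI{} thus contains many runs that share their queries.

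We work from the last round back to the first. An interpolation argument shows that if a folded word agrees with a rational function having few poles, then so does the word before the fold (Lemma~\ref{lem:lift}). Used repeatedly, this loses too much. We therefore prove a second statement that covers any number of consecutive rounds at once (Theorem~\ref{thm:poles}). It applies when the density of the accepted set hardly changes during those rounds. It says that the density of poles hardly changes either, and that each pole is cancelled in few conjugates. The density of the accepted set is monotone, so $O(1/\eps^2)$ such stretches cover the protocol. We arrive at a rational function that explains the input, and none of whose poles is shared by all its conjugates. The input is defined over $\F_q$, so this function has no poles.

Several ingredients have precedents. Guruswami and Xing~\cite{GX13} used Frobenius conjugates to decode RS codes with evaluation points in a subfield, an idea related to interleaved decoding~\cite{BKY03}. Interpolation with a formal challenge appears in~\cite{AS03,BCIKS23}. Lemma~\ref{lem:rank} is a determinant argument in the style of~\cite{GK16}. Section~\ref{sec:count} uses a weak form of Macaulay's bound on Hilbert functions. Dimension growth of function spaces is also used, for a different purpose, in~\cite{YZ26}.

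\paragraph{Organization of the rest of the paper}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:one} treats a single fold and shows that poles cannot be avoided there. Section~\ref{sec:poles} proves the main technical theorem. Section~\ref{sec:fri} applies it to \FRI{}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Fields}
Let $\F=\F_{q^e}$, with algebraic closure $\Fb$. The letter $\sigma$ denotes an element of $\Gal(\F/\F_q)$, extended to $\Fb$ as a power of Frobenius. Probabilities over $\sigma$ are uniform. Field automorphisms act on the values of words and on the coefficients of rational functions.

\paragraph{Domains}
Let $n$ be a power of two. The domain $D_0\subseteq\F_q$ is a coset of a subgroup of order $n$, multiplicative if $q$ is odd and additive if $q$ is even. Let $k=\rho n<n$ be a positive multiple of $2^r$, where $r\geq1$. For $0\le t<r$, the polynomial $\pi_t$ maps $D_t$ two-to-one onto $D_{t+1}$. It is $X^2$ in the multiplicative case. In the additive case it is $X(X+\kappa_t)$, where $\kappa_t$ is a difference of two distinct elements of $D_t$. Put $n_t=n/2^t$ and $k_t=k/2^t$.

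For $a<b$, write $\pi_{a,b}=\pi_{b-1}\circ\dots\circ\pi_a$, and let $\pi_{a,a}=X$. When $a,b$ are understood, put $M=2^{b-a}$ and $Y=\pi_{a,b}(X)$. There is a group $G$ of $M$ scalings or translations, defined over $\F_q$, that preserves $Y$ and $D_a$. Hence $\F(X)$ is a Galois extension of $\F_q(Y)$ with group
\[
\Gamma=\Gal(\F/\F_q)\times G .
\]
The group $\Gamma$ also acts on words $D_a\to\F$, compatibly with evaluation.

\paragraph{Rational functions}
For $g=N/B$ in lowest terms, let $\deg g=\deg N-\deg B$. Let $\ord_x g$ be its order of vanishing at $x\in\Fb$. The \emph{pole count} of $g$ at layer $t$ is
\[
P_t(g)=\max\{\deg B,\ \deg N-k_t+1\}.
\]
Thus $P_t(g)\le d$ exactly when $g$ is a quotient with denominator of degree at most $d$ and numerator of degree at most $k_t-1+d$. If $\deg g<k_t$, then $P_t(g)$ is the number of poles of $g$ in $\Fb$, with multiplicity. We say that $g$ \emph{agrees} with a word $f$ at $x$ if $g$ is regular at $x$ and $g(x)=f(x)$.

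\paragraph{Folding}
Every word $f:D_t\to\F$ can be written uniquely as $f(x)=f\ev(\pi_t(x))+xf\od(\pi_t(x))$. Its fold by $z\in\F$ is the word $H_z[f]=f\ev+zf\od$ on $D_{t+1}$. The same formulas define the fold of a rational function. Iterating, every $g\in\F(X)$ has unique components $g[I]\in\F(Y)$, indexed by $I\subseteq\{a,\dots,b-1\}$, with
\begin{equation}\label{eq:comp}
g=\sum_I g[I](Y)\prod_{t\in I}\pi_{a,t}(X).
\end{equation}
The successive fold of $g$ by $z=(z_a,\dots,z_{b-1})$ is $H_z[g]=\sum_I g[I]\prod_{t\in I}z_t$. The products in~\eqref{eq:comp} have degrees $0,\dots,M-1$. So a polynomial of degree $d$ has polynomial components of degree at most $d/M$.

\paragraph{Parameters}
Fix $0<\eps<1-\rho$ and set
\[
m=\lceil100/\eps\rceil,\qquad s=m^{22},\qquad Q=q^m,\qquad \nu=rQ^s/|\F|.
\]
We use freely that $r\le n\le q$, that $m^{12}<2^{m-2}$, and hence that $Q\ge m^{12}q^2$. Let $\tau$ be the automorphism $x\mapsto x^Q$ of $\Fb$.

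\subsection{Conjugate challenges}

\begin{lemma}\label{lem:conj}
Let $R$ be a nonzero polynomial over $\Fb$ in variables $Z_{j,t}$, for $0\le j<s$ and $a\le t<b$, of degree less than $Q$ in each variable. For uniform $z\in\F^{b-a}$, the probability that $R$ vanishes at $Z_{j,t}=\tau^jz_t$ is at most $\nu$.
\end{lemma}
\begin{proof}
The substitution $Z_{j,t}=Z_t^{Q^j}$ sends distinct monomials to distinct monomials. It gives a nonzero polynomial of total degree less than $rQ^s$. Apply the Schwartz--Zippel lemma.
\end{proof}

\section{Distance Preservation up to a Few Poles}\label{sec:one}

We begin with the objects that replace the list of nearby codewords.

\begin{definition}[Explanations]
For $0\le a<b\le r$ and $f:D_a\to\F$, let $\G_{a,b}(f)$ be the finite set of $g\in\F(X)$ such that:
\begin{itemize}
\item $P_a(g)\le n_a/m^2$, and
\item for some $S\subseteq D_b$ with $|S|\ge(\rho+\eps)n_b$, the function $g$ agrees with $f$ at all but at most $n_a/m^2$ points of $\pi_{a,b}^{-1}(S)$.
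\end{itemize}
\end{definition}

There may be very many explanations, but they span a small space.

\begin{lemma}[Rank bound]\label{lem:rank}
The $\F_q(Y)$-span of $\{(1,g)\mid g\in\G_{a,b}(f)\}$ has dimension at most $m$.
\end{lemma}
\begin{proof}
Suppose that $(1,h_0),\dots,(1,h_m)$ are independent, where $h_i=N_i/B_i\in\G_{a,b}(f)$ is in lowest terms. Then $h_1-h_0,\dots,h_m-h_0$ are independent over the fixed field of $\Gamma$. By Dedekind's lemma on the independence of automorphisms, there are $\gamma_1,\dots,\gamma_m\in\Gamma$ for which the matrix with rows
\begin{equation}\label{eq:matrix}
(1,\gamma_1h_i,\dots,\gamma_mh_i),\qquad 0\le i\le m,
\end{equation}
is invertible. Multiply row $i$ by $\prod_l\gamma_lB_i$. The determinant becomes a nonzero polynomial of degree at most $mk_a+(m+1)n_a/m$.

Call row $i$ \emph{good} at $x\in D_a$ if $\gamma_lh_i$ agrees with $\gamma_lf$ at $x$ for every $l$. The group $G$ preserves each set $\pi_{a,b}^{-1}(S)$, so each row is good at no fewer than $(\rho+\eps-1/m)n_a$ points. The rows that are good at $x$ are proportional at $x$. If there are $c$ of them, the determinant vanishes at $x$ to order at least $c-1$. Therefore
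\[
(m+1)(\rho+\eps-1/m)-1\le m\rho+(m+1)/m .
\]
This gives $(m+1)(\eps-2/m)\le1$, contrary to the choice of $m$.
\end{proof}

\begin{lemma}[Undoing one fold]\label{lem:lift}
Fix $f:D_t\to\F$. Except with probability $2\nu$ over $z\in\F$, the following holds. Let $S\subseteq D_{t+1}$ have size at least $(\rho+\eps)n_{t+1}$. Let $h\in\F(Y)$ agree with $H_z[f]$ on $S$, with $\deg h<k_{t+1}$ and $P_{t+1}(h)\le n_{t+1}/m^5$. Then there is $g\in\F(X)$ such that:
\begin{itemize}
\item $H_z[g]=h$,
\item $\deg g<k_t$ and $P_t(g)\le n_t/m^2$, and
\item $g$ agrees with $f$ on $\pi_t^{-1}(S)$.
\end{itemize}
\end{lemma}
\begin{proof}
\emph{Interpolation.} Put $w=4m^2$ and $d_0=\lfloor2n_{t+1}/w\rfloor$. We seek $A_0,\dots,A_{w-1}\in\F[Y,Z_0,\dots,Z_{w-1}]$, of degree at most $d_0$ in $Y$ and less than $Q$ in each $Z_i$, such that
\begin{equation}\label{eq:interp}
\sum_{i<w}A_i(y,Z)\bigl(\tau^if\ev(y)+Z_i\,\tau^if\od(y)\bigr)=0\quad\text{in $\F[Z]$, for every }y\in D_{t+1}.
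\end{equation}
There are more than $2n_{t+1}Q^w$ unknowns and at most $n_{t+1}(Q+1)^w\le2n_{t+1}Q^w$ equations. Fix a solution and an index $j$ with $A_j\ne0$. Differentiating~\eqref{eq:interp} with respect to $Z_j$ gives
\begin{equation}\label{eq:deriv}
A_j(y,Z)\,\tau^jf\od(y)=-\sum_{i<w}\frac{\partial A_i}{\partial Z_j}(y,Z)\bigl(\tau^if\ev(y)+Z_i\,\tau^if\od(y)\bigr).
\end{equation}
Write $\mathbf z=(\tau^iz)_{i<w}$. By Lemma~\ref{lem:conj}, the polynomial $A_j(Y,\mathbf z)$ is nonzero except with probability $\nu$. This event does not depend on $S$ or $h$.

Given $S$ and $h$, define $g$ by
\[
\tau^jg\od=-\frac{1}{A_j(Y,\mathbf z)}\sum_{i<w}\frac{\partial A_i}{\partial Z_j}(Y,\mathbf z)\,\tau^ih,\qquad g\ev=h-zg\od .
\]
Then $H_z[g]=h$. Let $B$ be the denominator of $h$. The two components have the common denominator $\tau^{-j}\bigl(A_j(Y,\mathbf z)\prod_i\tau^iB\bigr)$, of degree at most $d=d_0+wP_{t+1}(h)$. Their numerators have degree less than $k_{t+1}+d$. Hence
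\[
P_t(g)\le2d\le(2/w+w/m^5)\,n_t\le n_t/m^2 .
\]
By~\eqref{eq:deriv}, $g$ agrees with $f$ on $\pi_t^{-1}(S)$ except above at most $d_0$ points of $S$. So $g\in\G_{t,t+1}(f)$.

\emph{Removing the exceptions.} By Lemma~\ref{lem:rank}, the triples $(1,g\ev,g\od)$, for all $g\in\G_{t,t+1}(f)$, span an $\F_q(Y)$-space $W$ of dimension at most $m$. Fix $y\in D_{t+1}$ and evaluate at $y$ the elements of $W$ that are regular there. The values form an $\F_q$-space of dimension at most $m$. Indeed, any $\F_q(Y)$-dependence can be scaled so that its coefficients are regular at $y$ and do not all vanish there.

Exclude $z$ if some such value $(c,p_0,p_1)$ makes $(p_0-cf\ev(y),\,p_1-cf\od(y))$ a nonzero vector orthogonal to $(1,z)$. This excludes at most $q^m$ challenges for each $y$. Do the same at $y=\infty$, with $g\ev,g\od$ divided by $Y^{k_{t+1}-1}$ and with $f\ev(\infty)=f\od(\infty)=0$. The excluded challenges have total probability at most $(q+1)q^m/|\F|\le\nu$.

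Let $y\in S$. Suppose that $g\ev$ or $g\od$ has a pole at $y$. Multiplying the triple by the appropriate power of $Y-y$ gives a nonzero value $(0,p_0,p_1)$. Since $h$ is regular at $y$, we have $p_0+zp_1=0$, so $z$ was excluded. Thus both components are regular at $y$. Since $h(y)=H_z[f](y)$, the case $c=1$ shows that they equal $f\ev(y)$ and $f\od(y)$. At infinity, the first argument shows that both components have degree less than $k_{t+1}$. So $\deg g<k_t$.
\end{proof}

\subsection{Necessity of poles}\label{sec:tight}

The function $g$ in Lemma~\ref{lem:lift} need not be a polynomial, even when $h$ is one. This follows from the known conversion of lists into bad challenges~\cite{CS25,BCHKS25}, which we recall.

\begin{lemma}\label{lem:tight}
Let $e\ge2$ and $\alpha>\rho$. Suppose that $u:D_1\to\F_q$ agrees on at least $\alpha n_1$ points with each of at least $|\F|$ polynomials of degree less than $k_1$. Then there is $f:D_0\to\F$ with the following property. For at least a $1/k$ fraction of $z\in\F$, the word $H_z[f]$ equals a polynomial of degree less than $k_1$ on a set $S$ of size at least $\alpha n_1$, while no polynomial of degree less than $k$ equals $f$ on $\pi_0^{-1}(S)$.
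\end{lemma}
\begin{proof}
Two independent random members of the list collide at a random point of $\F\setminus\F_q$ with probability at most $(1+2(k_1-1))/|\F|\le k/|\F|$. So at some such point $v$, the list takes at least $|\F|/k$ values. Put $f\ev=u/(Y-v)$ and $f\od=-1/(Y-v)$. If $z=p(v)$ with $p$ in the list, then $H_z[f]$ equals the polynomial $(p-z)/(Y-v)$ wherever $u=p$. However, $f\od$ agrees with any polynomial of degree less than $k_1$ on at most $k_1$ points.
\end{proof}

\paragraph{Discussion}
Let $n_1$ be a power of $16$ and $D_1=\F_{n_1}$. By \cite[Theorem~1.1]{AGG26}, some word has agreement $1/2-o(1)$ with $n_1^{\Omega(\log n_1)}$ codewords of rate $1/4$. Take $q=n_1^2$, and let $D_0$ be the preimage of $D_1$ under $X^2+X$. Lemma~\ref{lem:tight} then applies for every fixed $e\ge2$ and all large $n$. So Theorem~\ref{thm:intro} is false for general $\F$-valued inputs. The prover's messages are $\F$-valued, so a proof of the theorem has to connect the later rounds to the input.

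\section{The Pole Preservation Theorem}\label{sec:poles}

We measure how widely the conjugates of a rational function share a pole by
\[
\sh(g)=\max_{x\in\Fb}\ \Pr_\sigma[\,x\text{ is a pole of }\sigma g\,].
\]
The losses in the following theorem do not depend on the number of folds.

\begin{theorem}[Pole preservation]\label{thm:poles}
Fix $a<b$ and $f:D_a\to\F$. Except with probability $(Q^{6m}+1)\nu$ over $z\in\F^{b-a}$, every $g\in\G_{a,b}(f)$ with $\deg g<k_a$ and $\sh(H_z[g])\le1/(4m)$ satisfies
\[
\sh(g)\le\sh(H_z[g])+\frac{3m}{s}
\qquad\text{and}\qquad
\frac{P_a(g)}{n_a}\le\frac{P_b(H_z[g])}{n_b}+\frac1{m^7}.
\]
\end{theorem}

Throughout this section, write $\G=\G_{a,b}(f)$ and assume that it is nonempty. By Lemma~\ref{lem:rank}, choose $h_0,\dots,h_{m'}\in\G$, with $m'<m$, such that the $(1,h_i)$ form a basis of the span. As in~\eqref{eq:matrix}, choose $\gamma_1,\dots,\gamma_{m'}\in\Gamma$ making the matrix with rows $(1,\gamma_1h_i,\dots,\gamma_{m'}h_i)$ invertible. It follows that every $\F_q(Y)$-linear map $L:\F(X)\to\F(X)$ satisfies
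\begin{equation}\label{eq:coords}
L(g)=\lambda_0+\sum_{l=1}^{m'}\lambda_l\,\gamma_lg\qquad\text{for all }g\in\G,
\end{equation}
with coefficients $\lambda_l\in\F(X)$ that do not depend on $g$. To see this, solve for the coefficients on the basis and extend by linearity.

\subsection{Few conjugates cancel at one point}

Say that $(z,g)$ \emph{cancels} at $y\in\Fb$ if $\ord_yH_z[g]>\min_I\ord_yg[I]$.

\begin{lemma}\label{lem:local}
Except with probability $Q^{6m}\nu$ over $z$, the following holds. For every $g\in\G$ and $y\in\Fb$, fewer than $3m$ of the pairs $(\tau^jz,\tau^jg)$, $0\le j<s$, cancel at $y$.
\end{lemma}
\begin{proof}
We first bound the degrees of the components. Write $h_i=N_i/B_i$, and multiply numerator and denominator by $\prod_{\gamma\in G\setminus\{1\}}\gamma B_i$. The denominator becomes a polynomial in $Y$ of degree at most $n_a/m^2$. The components of the numerator have degree at most $k_b+n_a/m^2$. Over one common denominator, all the $h_i[I]$ therefore have numerators of degree at most $k_b+n_a/m\le q$. Each $g\in\G$ equals $\sum_ic_ih_i$ with $c_i\in\F_q(Y)$, and then $(\tau^jg)[I]=\sum_ic_i\,\tau^j(h_i[I])$.

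Suppose that $(z,g)$ cancels at $y$. Expand $\sum_Ig[I]Z^I$ in powers of $Y-y$, where $Z^I=\prod_{t\in I}Z_t$. The leading coefficient is a nonzero multilinear polynomial in $Z$ that vanishes at $z$. Substitute $z_a,z_{a+1},\dots$ in turn, and let $z_t$ be the substitution that first makes it zero. Just before that step, some monomial $Z^I$ in the variables after $Z_t$ has a nonzero coefficient that is linear in $Z_t$ and vanishes at $z_t$. Consequently, after $z_a,\dots,z_{t-1}$ are substituted in $\sum_{I'}g[I']Z^{I'}$, the ratio of the coefficients of $Z^I$ and $Z_tZ^I$ is regular at $y$, with value $-z_t$.

Now suppose that cancellation at $y$ occurs for all $j$ in a set $J$ of size $3m$. Record the resulting triples $(j,t_j,I_j)$. There are at most $(srn)^{3m}\le Q^{6m}$ possible records, so it suffices to bound the probability of one record by $\nu$.

Fix a record. Let $Z'$ consist of the variables $Z_{j,t}$ with $j\in J$ and $a\le t<t_j$. Their number is $v\le3mr$. Let $z'$ be the corresponding values $\tau^jz_t$. The $j$th ratio has the form $A_j(Y,z',c)/A'_j(Y,z',c)$, with nonzero denominator. Here $A_j,A'_j\in\F[Y,Z',C_0,\dots,C_{m'}]$ depend only on the record. They are linear in $C$, multilinear in the variables of $Z'$ with index $j$, free of the other variables of $Z'$, and of degree at most $q$ in $Y$.

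Put $\Delta=3mq$. We seek $R(Z',(W_j)_{j\in J})$, of degree less than $Q$ in each variable of $Z'$ and less than $\Delta$ in each $W_j$, such that
\[
\prod_{j\in J}(A'_j)^{\Delta-1}\cdot R\bigl(Z',(-A_j/A'_j)_{j\in J}\bigr)=0\quad\text{in }\F[Y,Z',C].
\]
There are $Q^v\Delta^{3m}$ unknowns. The left side has degree less than $Q+\Delta$ in each variable of $Z'$, and less than $\Delta^2$ in $Y$ and in each $C_i$. Since $v\Delta\le Q$, the number of equations is at most
\[
(Q+\Delta)^v\Delta^{2m+2}\le3Q^v\Delta^{2m+2}<Q^v\Delta^{3m}.
\]
So a nonzero $R$ exists. Substituting $z'$ and $c$, and then evaluating the ratios at $y$, gives $R(z',(\tau^jz_{t_j})_{j\in J})=0$. By Lemma~\ref{lem:conj}, this has probability at most $\nu$.
\end{proof}

\subsection{Rarely shared poles lie in a fixed set}

Call $g\in\G$ \emph{scattered} if for every $y\in\Fb$,
\[
\Pr_\sigma[\,\sigma g\text{ has a pole in }\pi_{a,b}^{-1}(y)\,]\le\frac1{2m}.
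\]

\begin{lemma}\label{lem:divisor}
There is $\mu:\Fb\to\mathbb Z_{\ge0}$ with $\sum_x\mu(x)\le2mn_a$ such that every scattered $g\in\G$ has pole order at most $\mu(x)$ at every $x\in\Fb$.
\end{lemma}
\begin{proof}
For each $\sigma$, the matrix with rows $(1,\sigma\gamma_1h_i,\dots,\sigma\gamma_{m'}h_i)$ is invertible. As in~\eqref{eq:coords}, we obtain
\[
g=\lambda_{\sigma,0}+\sum_l\lambda_{\sigma,l}\,\sigma\gamma_lg\qquad\text{for all }g\in\G .
\]
Multiply the equation for $g=h_i$ by $B_i\prod_l\sigma\gamma_lB_i$. By Cramer's rule, the $\lambda_{\sigma,l}$ have a common denominator $\Delta_\sigma$ of degree at most $m'k_a+(m'+1)^2n_a/m^2\le mn_a$.

Let $g$ be scattered and fix $x$. With probability at least $1/2$ over $\sigma$, all the functions $\sigma\gamma_lg$ are regular at $x$. For each such $\sigma$, the pole order of $g$ at $x$ is at most $\ord_x\Delta_\sigma$. So we may take $\mu(x)=\lfloor2\,\mathbf E_\sigma[\ord_x\Delta_\sigma]\rfloor$.
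\end{proof}

\subsection{Few poles are cancelled}\label{sec:count}

The poles that cancel may be any subset of this fixed set, and there are too many subsets for a union bound. We interpolate on the set of all bad outcomes instead.

\begin{lemma}\label{lem:count}
Let $\Omega$ be the set of pairs $(z,g)$ such that $z$ satisfies the conclusion of Lemma~\ref{lem:local}, $g\in\G$ is scattered, $\deg g<k_a$, and
\[
P_a(g)>M\cdot P_b(H_z[g])+n_a/m^7 .
\]
A uniform $z\in\F^{b-a}$ occurs in $\Omega$ with probability at most $\nu$.
\end{lemma}
\begin{proof}
Assume that $\Omega$ is nonempty. We work in $K=\Fb(X)$ and view functions of $Y$ as functions of $X$. For a polynomial over $K$, let $\ord_x$ be the least order of a coefficient. By Gauss's lemma, this is additive on products.

\emph{Coordinates.} For $\omega=(z,g)\in\Omega$, where $g$ has denominator $B$, put
\[
c(\omega)=\Bigl(\prod_l\gamma_lB\Bigr)\cdot(1,\gamma_1g,\dots,\gamma_{m'}g).
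\]
The entries are polynomials of degree at most $2n_a$, and the first entry $c_0(\omega)$ is nonzero. For $0\le j<s$, define the nonzero multilinear polynomial
\[
L_j(\omega)=c_0(\omega)\sum_I(\tau^jg)[I]\prod_{t\in I}Z_{j,t}.
\]
By~\eqref{eq:coords}, each of its coefficients is a fixed $K$-linear form in $c(\omega)$.

If $\Phi$ assigns to each $\omega$ a polynomial over $K$ in the $Z_{j,t}$, write $\widehat\Phi(\omega)\in K$ for its value at $Z_{j,t}=\tau^jz_t$. The amount of cancellation at $x$ in conjugate $j$ is
\[
\chi_{j,x}(\omega)=\ord_x\widehat L_j(\omega)-\ord_xL_j(\omega)\ \ge0 .
\]
By~\eqref{eq:comp}, the pole order of $g$ at $x$ exceeds that of $H_z[g]\circ\pi_{a,b}$ by at most $\chi_{0,x}(\omega)$. It is also at most $\mu(x)$. The function $g$ has $P_a(g)$ poles in $\Fb$, and $H_z[g]\circ\pi_{a,b}$ has at most $M\cdot P_b(H_z[g])$. Put $\mu_j(x)=\mu(\tau^{-j}x)$. Summing over $x$ and conjugating, we get
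\begin{equation}\label{eq:many}
\sum_x\min\{\chi_{j,x}(\omega),\mu_j(x)\}>n_a/m^7\qquad\text{for every $j$ and $\omega$.}
\end{equation}
By the choice of $z$, for each $x$ and $\omega$, fewer than $3m$ of the numbers $\chi_{j,x}(\omega)$ are positive.

\emph{Function spaces.} Put $\beta=m^{11}$, $w=m^{20}$ and $v=w(b-a)$. Split $\{0,\dots,s-1\}$ into $m^2$ blocks of size $w$. Let $V_{i,d}$ be the $K$-space of functions $\Omega\to K$ spanned by the following monomials. Each is a monomial of degree exactly $d$ in $c(\omega)$, times a monomial with exponents less than $Q$ in the values $\tau^jz_t$, where $j$ ranges over the first $i$ blocks.

\begin{claim}\label{clm:growth}
$\dim V_{i,\beta-1}\ge(1-m/\beta)\dim V_{i,\beta}$.
\end{claim}
\begin{proof}
Order the monomials lexicographically. Call one \emph{standard} if its function is outside the span of the smaller monomials of the same degree in $c$. The standard monomials of degree $d$ form a basis of $V_{i,d}$. Dividing a standard monomial by a variable $c_l$ that occurs in it leaves a standard monomial.

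Add up the exponents of all the $c_l$ over the standard monomials of degree $\beta$. The sum is $\beta\dim V_{i,\beta}$. Charge the exponent of $c_l$ to the quotient by $c_l$. A monomial of degree $\beta-1$ with exponents $d_l$ is charged at most $\sum_l(d_l+1)\le\beta+m$. Hence $\beta\dim V_{i,\beta}\le(\beta+m)\dim V_{i,\beta-1}$.
\end{proof}

\begin{claim}\label{clm:halve}
For $0\le i<m^2$, we have $\dim V_{i+1,\beta}\le\frac12Q^v\dim V_{i,\beta}$.
\end{claim}
\begin{proof}
Let $J$ be block $i+1$. Let $E$ be the space of polynomials with coefficients in $V_{i,\beta}$ in the $v$ variables $Z_{j,t}$, $j\in J$, of degree less than $Q$ in each. Its dimension is $N=Q^v\dim V_{i,\beta}$. The map $\Phi\mapsto\widehat\Phi$ sends $E$ onto $V_{i+1,\beta}$. We show that its kernel has dimension at least $N/2$.

For $j\in J$, let $E_j\subseteq E$ consist of the products $L_j\Psi$. Here $\Psi$ has coefficients in $V_{i,\beta-1}$, degree less than $Q-1$ in each variable with index $j$, and degree less than $Q$ in the others. Multiplication by $L_j$ is injective, because $L_j(\omega)\ne0$ for every $\omega$. By Claim~\ref{clm:growth},
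\[
\dim(E/E_j)\le(m/\beta+r/Q)N\le2mN/\beta .
\]

Let $\mathcal O_x\subset K$ be the ring of functions regular at $x$. Let $E^x$ be the set of $\Phi\in E$ with $\ord_x\Phi(\omega)\ge0$ for all $\omega$. This is a free $\mathcal O_x$-module of rank $N$. Its quotient by $E^x\cap E_j$ is torsion-free, hence free of rank $\dim(E/E_j)$. So the submodule
\[
U_{j,x}=(E^x\cap E_j)+(X-x)^{\mu_j(x)}E^x
\]
has codimension at most $2mN\mu_j(x)/\beta$ in $E^x$ over $\Fb$.

If $\Phi=L_j\Psi\in E^x$, Gauss's lemma gives $\ord_x\Psi(\omega)\ge-\ord_xL_j(\omega)$. Substituting constants for the variables cannot lower the order, so $\ord_x\widehat\Phi(\omega)\ge\chi_{j,x}(\omega)$. Therefore
\begin{equation}\label{eq:vanish}
\ord_x\widehat\Phi(\omega)\ge\min\{\chi_{j,x}(\omega),\mu_j(x)\}\qquad\text{for all }\Phi\in U_{j,x}\text{ and }\omega\in\Omega .
\end{equation}

Choose a $K$-basis of $E$ consisting of monomials, and put $\theta=4m^{11}n_a$. The combinations of this basis with coefficients in $\Fb[X]$ of degree less than $2\theta$ form an $\Fb$-space of dimension $2\theta N$. It lies in every $E^x$. Let $\Lambda$ be the subspace of combinations that lie in every $U_{j,x}$. By Lemma~\ref{lem:divisor}, this imposes at most
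\[
w\cdot2mn_a\cdot2mN/\beta=\theta N
\]
linear conditions, so $\dim_{\Fb}\Lambda\ge\theta N$. If the $K$-span of $\Lambda$ has dimension $N'$, then projection to some $N'$ coordinates is injective on it. Hence $\theta N\le2\theta N'$, that is, $N'\ge N/2$.

Finally, let $\Phi\in\Lambda$ and $\omega\in\Omega$. Then $\widehat\Phi(\omega)$ is a polynomial of degree less than $2\theta+2\beta n_a=10m^{11}n_a$. By~\eqref{eq:vanish} and~\eqref{eq:many}, its number of zeros, with multiplicity, is at least
\[
\sum_x\max_{j\in J}\min\{\chi_{j,x}(\omega),\mu_j(x)\}
\ \ge\ \frac1{3m}\cdot\frac{wn_a}{m^7}\ =\ \frac{m^{12}n_a}{3}\ >\ 10m^{11}n_a .
\]
So $\widehat\Phi=0$, and the $K$-span of $\Lambda$ lies in the kernel.
\end{proof}

We now finish the proof of the lemma. We have $\dim V_{0,\beta}\le(\beta+1)^m<2^{m^2}$. Applying Claim~\ref{clm:halve} to each block gives $\dim V_{m^2,\beta}<Q^{s(b-a)}$. This space contains $c_0^\beta$ times each of the $Q^{s(b-a)}$ monomials in the $\tau^jz_t$, so these functions are dependent over $K$. Divide the dependence by $c_0^\beta$, clear denominators, and extract a nonzero coefficient of a power of $X$. The result is a nonzero polynomial over $\Fb$, of degree less than $Q$ in each variable, that vanishes at $(\tau^jz_t)_{j,t}$ whenever $z$ occurs in $\Omega$. Lemma~\ref{lem:conj} completes the proof.
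\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poles}]
Let $z$ satisfy the conclusion of Lemma~\ref{lem:local} and not occur in $\Omega$. Let $g$ be as in the theorem, and fix $y\in\Fb$. For each $\sigma$, apply Lemma~\ref{lem:local} at the point $\sigma^{-1}y$. It shows that fewer than $3m$ of the $s$ pairs $(\sigma\tau^jz,\sigma\tau^jg)$ cancel at $y$. Averaging over $\sigma$ gives
\[
\Pr_\sigma[(\sigma z,\sigma g)\text{ cancels at }y]\le3m/s .
\]
If $\sigma g$ has a pole above $y$, then by~\eqref{eq:comp} one of its components has a pole at $y$. In that case either $\sigma(H_z[g])$ has a pole at $y$, or $(\sigma z,\sigma g)$ cancels there. Hence
\[
\Pr_\sigma[\sigma g\text{ has a pole in }\pi_{a,b}^{-1}(y)]\le\sh(H_z[g])+3m/s\le1/(2m).
\]
This proves the first inequality and shows that $g$ is scattered. The second inequality follows because $(z,g)\notin\Omega$.
\end{proof}

\section{\FRI{}}\label{sec:fri}

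\subsection{The protocol}

We recall the protocol of~\cite{BBHR18}, in essentially the form used in~\cite{BGKS20}. The input is a word $f_0$ on $D_0$.

\medskip\noindent\textbf{\commit{} phase.} For $t=0,\dots,r-1$:
\begin{enumerate}
\item The verifier sends a uniform $z_t\in\F$.
\item The prover sends an oracle $f_{t+1}:D_{t+1}\to\F$. An honest prover sends $H_{z_t}[f_t]$. The last word $f_r$ is sent as a polynomial of degree less than $k_r$.
\end{enumerate}

\noindent\textbf{\query{} phase.} Repeat $\ell$ times, and accept if no repetition rejects:
\begin{enumerate}
\item Choose a uniform $x_0\in D_0$, and put $x_{t+1}=\pi_t(x_t)$.
\item Reject if $H_{z_t}[f_t](x_{t+1})\ne f_{t+1}(x_{t+1})$ for some $t<r$.
\end{enumerate}

The protocol has perfect completeness. For constant $k_r$, the prover uses $O(n)$ operations in $\F$, and the verifier uses $O(\log n)$ per repetition~\cite{BBHR18}.

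After the \commit{} phase, define $T_r=D_r$ and
\[
S_{t+1}=\{y\in T_{t+1}\mid H_{z_t}[f_t](y)=f_{t+1}(y)\},\qquad T_t=\pi_t^{-1}(S_{t+1}).
\]
A repetition accepts exactly when $x_0\in T_0$.

\subsection{Analysis}

\begin{theorem}[\FRI{} soundness]\label{thm:fri}
Fix $f_0:D_0\to\F$ and any prover. Except with probability $q^{2m^{23}-e}$ over the \commit{} phase, if $|T_0|\ge(\rho+\eps)n$ then the following hold.
\begin{enumerate}
\item \textbf{General inputs.} The word $f_0$ agrees on $T_0$ with some $g\in\F(X)$ that has degree less than $k$ and at most $n/m^5$ poles.
\item \textbf{Inputs over the base field.} If $f_0$ takes values in $\F_q$, then $g\in\F_q[X]$.
\end{enumerate}
In particular, a word $f_0:D_0\to\F_q$ that is $\delta$-far from $\RS[\F_q,D_0,\rho]$ is accepted with probability at most
\[
q^{2m^{23}-e}+\max\{1-\delta,\ \rho+\eps\}^\ell .
\]
\end{theorem}

\begin{example}
Fix $\rho$ and let $q=\poly(n)$. For constant $\eps$, a challenge field of size $2^\lambda n^{\poly(1/\eps)}$ makes the first term at most $2^{-\lambda}$. The theorem is uniform in $\eps$, so we may also take $\eps=1/\log^2n$, with $e=\poly(\log n)+\lceil\lambda/\log_2 q\rceil$. At that gap, counting shows that some words have $2^{\Omega(n)}$ codewords with agreement at least $\rho+\eps$.
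\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:fri}]
The word $f_a$ is fixed before $z_a,z_{a+1},\dots$ are drawn. We may therefore apply Lemma~\ref{lem:lift} to every $f_t$ with $t<r$, and Theorem~\ref{thm:poles} to $f_a$ for every pair $a<b$. All their conclusions hold except with probability
\[
r^2(Q^{6m}+3)\nu\le Q^{2s}/|\F|=q^{2m^{23}-e}.
\]
Assume that they hold and that $|T_0|\ge(\rho+\eps)n$.

\emph{Stretches.} The densities $\alpha_t=|T_t|/n_t$ satisfy $\rho+\eps\le\alpha_0\le\dots\le\alpha_r=1$, and $S_{t+1}$ has density $\alpha_t$. Call $\lfloor m^2(1-\alpha_t)\rfloor$ the \emph{level} of $t$. Levels are nonincreasing in $t$ and less than $m^2$. For $t<r$, let $b(t)$ be the first index after $t$ of smaller level, or $r$ if there is none. Then
\begin{equation}\label{eq:stretch}
\alpha_{b(t)-1}-\alpha_t<1/m^2 .
\end{equation}
Define $d_r=0$ and $d_t=d_{b(t)}+1$. By induction, $d_t$ is at most one more than the level of $t$, so $d_t\le m^2$.

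\emph{Induction.} We construct $g_r,g_{r-1},\dots,g_0$ with these properties:
\begin{enumerate}
\item[(i)] $\deg g_t<k_t$, and $g_t$ agrees with $f_t$ on $T_t$;
\item[(ii)] $H_{z_t}[g_t]=g_{t+1}$ if $t<r$;
\item[(iii)] $P_t(g_t)\le d_tn_t/m^7$ and $\sh(g_t)\le3md_t/s$.
\end{enumerate}
Property (iii) implies $P_t(g_t)\le n_t/m^5$ and $\sh(g_t)\le1/(4m)$.

Take $g_r$ to be the final polynomial. Given $g_{t+1},\dots,g_r$, apply Lemma~\ref{lem:lift} with $S=S_{t+1}$ and $h=g_{t+1}$. This gives $g_t$ satisfying (i) and (ii), with the weaker bound $P_t(g_t)\le n_t/m^2$.

To recover (iii), let $b=b(t)$. The set $\pi_{t,b}^{-1}(S_b)$ contains $T_t$ and has density $\alpha_{b-1}$. By~\eqref{eq:stretch}, $g_t$ agrees with $f_t$ at all but $n_t/m^2$ of its points. Hence $g_t\in\G_{t,b}(f_t)$. By (ii), the fold of $g_t$ by $(z_t,\dots,z_{b-1})$ is $g_b$. Theorem~\ref{thm:poles} and property (iii) at $b$ now give property (iii) at $t$.

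\emph{Conclusion.} The function $g=g_0$ proves the first assertion. Suppose that $f_0$ takes values in $\F_q$. For every $\sigma$, the function $\sigma g$ also agrees with $f_0$ on $T_0$. The numerator of $g-\sigma g$ has degree less than $k+2n/m^5<|T_0|$, so $\sigma g=g$. If $g$ had a pole, we would have $\sh(g)=1$, contradicting (iii). Thus $g$ is a polynomial over $\F_q$ of degree less than $k$. If $f_0$ is $\delta$-far from the code, it follows that $|T_0|\le(1-\delta)n$. The stated bound follows because the $\ell$ repetitions are independent.
\end{proof}

\end{document}
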